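\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\zz}{\mathbf{z}}

\begin{document}

\title{Stable reduction in $p$-adic Lie towers of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the stable reduction at $p$ of the $p^n$-division curves
of an arbitrary one-parameter family of abelian varieties in characteristic zero.
We show that the genus of the irreducible components is bounded
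independently of $n$, except above finitely many points and
finitely many arbitrarily thin annuli.
An example shows that the annuli cannot be omitted.
For a compact curve in a Rapoport-Zink space, there are no exceptions.
These results follow from a boundedness theorem for all
$p$-adic Lie towers whose inertia groups have constant dimension.
The prime $p=2$ is allowed in the boundedness theorems.
\end{abstract}

\section*{Introduction}
Let $p$ be a prime number, and let $\C$ be a complete algebraically closed
extension of $\Q_p$.
Let $X$ be a smooth curve over $\C$ with a $\Z_p$-local system $\LL$,
for example the Tate module of an abelian scheme.
We write $X_n$ for the finite \'etale covering of $X$
which parametrizes the bases of $\LL/p^n$.
The stable reductions of the curves $X_n$ are governed by wild ramification,
and have been determined only for special towers.

For modular curves and Lubin-Tate curves of low level,
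they are calculated in \cite{Ed}, \cite{CM} and \cite{IT}.
For the Lubin-Tate curve with level three over a local field with
$q$ residue classes, Imai-Tsushima \cite{IT} find that
the components of positive genus are
\[
 x^qy-xy^q=1,\qquad z^q-z=w^2\ \ (q \textrm{ odd}),\qquad
 z^2+z=w^3\ \ (q \textrm{ even}).
\]
Weinstein \cite{We} proves for odd $q$ that no new curve appears at any
higher level, up to purely inseparable maps.
Thus the genus of the Lubin-Tate curve grows with the level,
but the genus of each component stays bounded.
His proof uses CM points, the theory of types and
non-abelian Lubin-Tate theory.
The other classical example is the tower of Fermat curves, whose
stable reduction is calculated from the equations in \cite{CMc}.

Our aim is to see how much of this boundedness holds for a general tower,
where there are neither equations nor Hecke correspondences.
We regard a component of the stable reduction as a point of the
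Berkovich space of $X_n$.
The main result (Theorem \ref{main}) is the following.

\medskip
\noindent
\emph{Let $\LL$ be the Tate module of any abelian scheme over a smooth
algebraic curve $X$.
After removing from $X$ finitely many points and finitely many
open annuli, which can be taken arbitrarily thin,
the components above the remaining part have genus bounded independently of $n$.}
\medskip

\noindent
Here small punctured discs around the cusps are counted among the annuli.
The exceptional points are needed already for modular curves,
because of the Igusa curves.
The annuli are also needed.
Let $E_{\lambda}$ be the Legendre elliptic curve and $p$ be odd.
For the family $E_{\lambda}\times E_{\lambda+\sqrt{p}}$,
we find components which dominate the curves
\[
 z^p-z=w^{p^{n+1}+p^n-2}\qquad (n\geq 1)
\]
and approach the boundary of a supersingular disc (Theorem \ref{example}).
Hence Weinstein's finiteness fails for a fiber product of two modular towers.
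On the other hand, for a compact curve in any Rapoport-Zink space,
the genus is bounded without exception (Corollary \ref{RZ}).

The positive results come from a theorem on arbitrary local systems,
with no de Rham or arithmetic hypothesis (Theorem \ref{criterion}):
\emph{if $X$ is compact and the inertia groups at the points of type $2$
all have the same dimension, then the genus of the components is bounded
outside a finite set of points.}
We bound the genus, and do not show that the components fall into finitely
many isomorphism classes.
We have also not tried to decide whether the discs at the cusps can be omitted.

Our method is to compare the monodromy groups of concentric discs.
The key point is that a $p$-adic representation of the fundamental group
of a small disc varies analytically when the disc is dilated by
$\lambda \in \Z_p$.
It follows that dividing the radius by $p$ changes the monodromy group by a
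bounded index, however small the disc is.
Then each component appears already in a covering of bounded degree
of a suitable disc, where its genus is easy to bound.

The paper is organized as follows.
In Section \ref{prel}, we collect facts on $p$-adic Lie groups and
on coverings of curves.
In Section \ref{small}, we prove the analyticity of dilations and
the bound on the index.
In Section \ref{genus}, we prove the theorem on arbitrary local systems.
In Section \ref{pdiv}, we verify its hypothesis for curves in
Rapoport-Zink spaces.
In Section \ref{abel}, we prove the main theorem and give the example.

Several intermediate steps adapt known arguments.
The ramification theory of generic discs is due to Temkin \cite{Te}.
Proposition \ref{sen} is a form of Sen's theorem \cite{Se},
whose method is carried over to similar fields by Qiu-Yu \cite{QY}.
Lemma \ref{bdeg} follows L\"utkebohmert's use of the different \cite{Lu}.
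Proposition \ref{decomp} is a case of overconvergence by the
Tate-Sen method (cf.\ \cite{AB}, \cite{BC});
see \cite{CLWYZ} and \cite{DMY} for recent work on relative
period rings and connections.
Proposition \ref{open} is modeled on the theorem of the fixed part in
Hodge theory (cf.\ \cite{An}), and is close in spirit to \cite{HK}.

\subsection*{Notation}
Enlarging $\C$ changes the components only by an extension of the residue field.
Hence we assume that $\C$ is spherically complete with
$|\C^{\times}|=\mathbb{R}_{>0}$, and
$\C'$ always denotes an extension with the same properties.
Let $k$ be the residue field of $\C$.
We normalize the valuation by $v(p)=1$ and $|p|=p^{-1}$.

A curve means a separated smooth rigid analytic curve over $\C$,
regarded as a Berkovich space. It may have a boundary.
Each of its points is classical or of type $2$.
For $y$ of type $2$, let $g(y)$ be the genus of the
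residue field of $\mathcal{H}(y)$ over $k$.
The points with $g(y)>0$ correspond to the components of positive geometric
genus in a semi-stable model.
A branch at a point is a germ of a path starting there.
It is represented by arbitrarily thin open annuli,
which are punctured discs if the point is classical.
A triangulation of a compact curve is a finite set of points of type $2$,
called vertices, whose complement is a disjoint union of open discs and
finitely many open annuli.
Its skeleton is the union of the vertices and the skeleta of these annuli.

Let $h$ be the rank of $\LL$. We put $M=M_h(\Z_p)$ and $\Gamma(n)=1+p^nM$.
We call $\LL$ small if $\LL/p^2$ is trivial.
For a connected analytic domain $V$, let $G(V)\subset\GL_h(\Z_p)$ be the image
of the profinite fundamental group $\pi_1(V)$.
It is unchanged by an extension of $\C$.
Base points are chosen compatibly and omitted.
For $y$ of type $2$, let $G_y\supset I_y$ be the images of
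the absolute Galois group of $\mathcal{H}(y)$ and of its inertia subgroup.
We put
\[
 d(y)=\dim I_y,\qquad g_{\infty}(y)=\sup_n g(y_n),
\]
where $y_n\in X_n$ lies above $y$.
The function $d$ is compatible with pull-back to finite \'etale coverings.
The function $g_{\infty}$ is compatible with pull-back to $X_2$,
where $\LL$ becomes small.

\section{Preliminaries}\label{prel}
\subsection{Closed subgroups of $\Gamma(2)$}
Let $H\subset\Gamma(2)$ be a closed subgroup with Lie algebra $\mathfrak{h}$.
Then $\widehat{H}=\exp(\mathfrak{h}\cap p^2M)$ is a uniform group
containing $H$ as an open subgroup.
We put $c(H)=\log_p[\widehat{H}:H]$.
Let $L(H)$ be the $\Z_p$-span of $\log H$.

\begin{lem}\label{group}
1. We have $\widehat{H}\cap\Gamma(c(H)+2)\subset H$.\\
2. Let $n=c(H)+3$, and let $H'\subset\Gamma(2)$ be a closed subgroup with
$|H'\bmod p^n|\geq|H\bmod p^n|$.
Then $\dim H'\geq\dim H$. If equality holds, then $c(H')\leq c(H)$.\\
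3. The difference $c(H)-\log_p[\mathfrak{h}\cap p^2M:L(H)]$ is
non-negative and bounded in terms of $h$.
\end{lem}
\begin{proof}
We put $c=c(H)$ and $e=\dim H$.
The elements of $\widehat{H}\cap\Gamma(c+2)$ are $p^c$-th powers in the
pro-$p$ group $\widehat{H}$. This shows the first claim.

We have $|H\bmod p^n|\geq p^{e(n-2)-c}>p^{(e-1)(n-2)}$, and hence
$\dim H'\geq e$.
Assume $\dim H'=e$, and put $K_j=\widehat{H}'\cap\Gamma(j)$.
The $c+2$ groups $H'K_j$ for $2\leq j\leq n$ have index at most $p^c$
in $\widehat{H}'$. Hence $H'K_j=H'K_{j+1}$ for some $j<n$.
Since $K_{j+1}$ is the Frattini subgroup of $K_j$, we obtain $K_j\subset H'$.
This shows the second claim.

The exponential map identifies the normalized Haar measures of
$\mathfrak{h}\cap p^2M$ and $\widehat{H}$.
Hence the difference in the third claim is non-negative.
Since $H$ is torsion-free of rank at most $h^2$,
it has a uniform open subgroup $H_0$ of index $p^f$ with $f$ bounded in terms of $h$
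(\cite[Theorems 3.10 and 4.5]{DDMS}).
The set $\log H_0$ is a lattice (\cite[4.3]{DDMS}), and
$L(H)\subset p^{-f}\log H_0$. Hence the difference is at most $fh^2$.
\end{proof}

\subsection{Coverings of affinoids and annuli}
\begin{lem}\label{insep}
Let $V$ be a connected analytic domain containing a point $y$ of type $2$.
Let $N$ be an open normal subgroup of $G(V)$ with $N\cap G_y\subset I_y$.
Then $g_{\infty}(y)$ is the genus of a point above $y$ in the
covering of $V$ with group $G(V)/N$.
\end{lem}
\begin{proof}
Above this covering, the extensions of residue fields are normal with
trivial automorphism group. Hence they are purely inseparable, and preserve the genus.
\end{proof}

\begin{lem}[cf.\ \cite{Ra}]\label{purity}
Let $V$ be a connected affinoid curve with smooth reduction and Shilov point $y$.
In a connected Galois covering of $V$ with a pro-$p$ group,
the decomposition group at $y$ is the whole group.
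The quotient by the inertia group at $y$ has \'etale reduction,
and splits over every residue disc $U$ of $V$.
In particular, $G(U)\subset I_y$ if $\LL$ is small.
\end{lem}
\begin{proof}
We may consider finite coverings $V'\to V$.
The ring $\mathcal{O}(V')^{\circ}$ is finite over $\mathcal{O}(V)^{\circ}$.
It is flat, because its reduction is a reduced curve finite over a smooth curve.
Its discriminant is invertible on $V$, and hence has constant absolute value.
If the inertia group at $y$ is trivial, this value is $1$,
and the reduction of the covering is \'etale.
In particular, a covering which splits over $y$ is trivial.
A proper subgroup of a $p$-group lies in a normal subgroup of index $p$.
Hence the decomposition group is the whole group, and the claims follow.
\end{proof}

\begin{lem}\label{annulus}
Let $\LL$ be small on an open annulus $A$.
If $d$ has the constant value $e$ on the skeleton of $A$, then $\dim G(A)=e$.
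\end{lem}
\begin{proof}
We first consider a finite Galois covering of $A$ of $p$-power degree.
Take a point $y'$ above the skeleton, and a branch at $y'$ above the skeleton.
The stabilizer of the branch contains the inertia group at $y'$.
It acts on a thin annulus representing the branch, and
$k^{\times}$ has no $p$-torsion.
Hence it is equal to the inertia group at each point on the skeleton of
this thin annulus.

Assume that all inertia groups above the skeleton of $A$ are trivial.
By the last remark and Lemma \ref{purity}, the residual coverings are
\'etale over $\mathbb{P}^1_k$, and so are trivial.
Then the covering splits over each point of the skeleton and over each residue disc.
Hence it is trivial.
It follows that $G(A)$ is topologically generated by the inertia groups
along the skeleton, for any choice of their conjugates.

We lift the skeleton to a path in the whole tower, and take the
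groups $I_y\subset G_y$ along this path.
By the first paragraph, for each $n$ we have $I_y\subset I_{y_1}\Gamma(n)$
if $y_1$ is close to $y$.
Since the dimensions are equal, $y\mapsto\Lie I_y$ is a continuous map
from an interval to a Grassmannian over $\Q_p$.
Hence it has a constant value $\mathfrak{i}$.
All the groups $I_y$ lie in the group $\exp(\mathfrak{i}\cap p^2M)$,
and so does $G(A)$.
\end{proof}

\subsection{Generic discs}\label{generic}
Let $y$ be a point of type $2$ of a curve $Y$, and take $\bar{y}\in Y(\C')$ above $y$.
Let $U_y\subset Y_{\C'}$ be the residue disc containing $\bar{y}$ in the
base change of an affinoid with smooth reduction and Shilov point $y$.
We call it the generic disc, and identify it with the open unit disc
with center $\bar{y}$. All its points lie above $y$.

Let $Y'\to Y$ be a finite \'etale Galois covering, and let $I$ be the
inertia group at a point $y'$ above $y$.
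Only the identity fixes a generic geometric point of the residual curve.
Hence $U_{y'}\to U_y$ is a Galois covering with group $I$.
In particular, $G(U_y)=I_y$.
Up to an additive constant, a coordinate $w$ on $U_{y'}$ can be
taken to be a function defined over $\C$.
Hence, for $\sigma\in I$, the function $\sigma^*w-w$ has a constant valuation
$i(\sigma)>0$ on $U_{y'}$, which is finite if $\sigma\neq1$.
The norm of $w$ is a coordinate on $U_y$.
Hence the closed disc of radius $p^{-\nu}$ maps onto the closed disc of
radius $p^{-\phi(\nu)}$, where
\[
 \phi(\nu)=\sum_{\sigma\in I}\min(\nu,i(\sigma)).
\]
Therefore the monodromy group over the closed disc of radius $p^{-u}$ is
the normal subgroup $I^u=\{\sigma\mid \phi(i(\sigma))\geq u\}$. We put
\begin{equation}\label{diff}
 \delta(y'/y)=\sum_{\sigma\neq1}i(\sigma)
 =\int_0^{\infty}\bigl(1-|I^u|^{-1}\bigr)\,du .
\end{equation}
This is the valuation of the different.
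It equals $\phi(\nu)-\nu$ for large $\nu$, and is additive in towers.

The operator $N=\sigma^*-1$ on bounded functions has norm at most $p^{-i(\sigma)}$.
Expanding $(1+N)^p-1$ and applying it to $w$, we obtain
\begin{equation}\label{power}
 i(\sigma^p)\geq\min\bigl(p\,i(\sigma),1+i(\sigma)\bigr),\qquad
 i(\sigma)\leq\frac{1}{p-1}\ \textrm{ if $\sigma$ has order $p$}.
\end{equation}
In particular, $\delta(y'/y)\leq\log_p|I|$ if $I$ is a $p$-group.

\begin{prop}\label{sen}
For every disc $D\subset U_y$ with center $\bar{y}$, the group
$G(D)$ is open in $I_y$.
\end{prop}
\begin{proof}
For a character $\chi$ of a group $I$ as above, let $u(\chi)$ be the largest
$u$ such that $\chi$ is non-trivial on $I^u$. We put $u(1)=0$.
We first show
\begin{equation}\label{cyclic}
 u(\chi)-u(\chi^p)\geq\tfrac12\,u\bigl(\chi^{p^{m-1}}\bigr)
 \qquad\textrm{if }\chi^{p^m}=1.
\end{equation}
We may assume that $\chi$ has order $p^m$.
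Let $(p-1)t_1,\ldots,(p-1)t_m$ be the differents of the successive layers of
degree $p$ in the covering defined by $\chi$, and put $t_0=0$.
If $\sigma$ generates the group of the $j$-th and $(j+1)$-st layers together,
then $t_{j+1}=i(\sigma^p)$, and $t_j=p\,i(\sigma)$ by additivity.
Since $i(\sigma)\leq i(\sigma^p)\leq1/(p-1)$, we have $t_{j+1}\geq t_j$
by \eqref{power}.
We have $u(\chi)=(p-1)(t_1+\cdots+t_m)+t_m$.
Hence the left hand side of \eqref{cyclic} is $pt_m-t_{m-1}\geq(p-1)t_1$,
while $u(\chi^{p^{m-1}})=pt_1$. This shows \eqref{cyclic}.

We may assume that $D$ is closed of radius $p^{-u}$.
Suppose that $Q=I_y/G(D)$ has dimension $e>0$.
We take a uniform open normal subgroup $P$ of $Q$, and put $Q_n=P^{p^{n+1}}$.
Then $Q_n/Q_{n+m}\simeq(\Z/p^m)^e$ for $m\leq n+2$.
Let $\delta_n>0$ be the different of the layer with group $Q_n/Q_{n+1}$.
Since the covering with group $Q$ splits over $D$, we have
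$\sum_n\delta_n\leq u$ by \eqref{diff}.

By \eqref{diff}, the different of an abelian covering is the mean of $u(\chi)$
over all characters.
Taking the mean of \eqref{cyclic} over the characters of $Q_n/Q_{n+m}$, we obtain
$\delta_{n+m-1}\geq\delta_n/2$ for $1\leq m\leq n+2$.
Hence $\delta_{2n}+\delta_{2n+1}\geq\delta_n$ for $n\geq1$.
Then the sum of $\delta_n$ over $2^j\leq n<2^{j+1}$ is at least $\delta_1$ for every $j$.
This is a contradiction.
\end{proof}

\subsection{Coverings of bounded degree}
\begin{lem}\label{bdeg}
Consider a finite \'etale Galois covering of the open unit disc
whose degree $n$ is a power of $p$.
If $y'$ lies above the Shilov point of a closed disc of radius at most $p^{-1}$,
then $2g(y')\leq n\log_pn$.
\end{lem}
\begin{proof}
Let the closed disc have center $0$ and radius $p^{t_0}$.
For $t<0$, let $W_t$ be the inverse image of the closed disc of radius $p^t$,
and let $\Delta(t)$ be $n$ times the different above its Shilov point.
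We have $0\leq\Delta(t)\leq n\log_pn$.
By \cite{CTT}, the function $\Delta$ is continuous and piecewise linear.
The Riemann-Hurwitz formula for wide open domains \cite[\S4.5]{CTT},
applied over a slightly larger open disc, says that its right derivative is
\[
 n-\sum_W\bigl(2-2g(W)-e(W)\bigr).
\]
Here $W$ runs through the connected components of $W_t$,
$g(W)$ is the genus, and $e(W)\geq1$ is the number of branches leaving $W$.
There are at most $n$ components.
Hence the derivative is at least $2g(y')$ for $t\geq t_0$.
The claim follows, because $t_0\leq-1$.
\end{proof}

\section{Monodromy on small discs}\label{small}
In this section, we study how the monodromy group of a disc depends on the radius.

\subsection{Period rings}
Let $R$ be a perfectoid $\C$-algebra with the spectral norm.
For $0<s<1$, we put
\[
 \Lambda_s(R)=\Bigl\{x=\sum_{n\geq0}p^n[x_n]\in W(R^{\flat})\Bigm|
 |x_n|s^n\to0\Bigr\},\qquad |x|_s=\max_n|x_n|s^n .
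\]
This is a complete normed ring (\cite[5.1]{KL}).
The Frobenius $\varphi$ maps it to $\Lambda_{s^p}(R)$, and
$|\varphi(x)|_{s^p}=|x|_s^p$.
From now on, we fix $s=p^{-2}$.
Let $B(R)$ be the completion of $\Lambda_s(R)[1/p]$ for the norm
$\|x\|=\max(|x|_s^{1/2},|x|_{s^p}^{1/(2p)})$.
Let $B'(R)$ be the completion of $\Lambda_{s^p}(R)[1/p]$ for the norm
$|x|_{s^p}^{1/(2p)}$.
These are Banach algebras over $\Q_p$.
The inclusion and $\varphi$ induce two maps $B(R)\to B'(R)$.
The relative Fargues-Fontaine curve is obtained from the affinoid with ring
$B(R)$ by gluing along these two maps.

For a connected affinoid curve $V$ with a classical base point,
let $\overline{R}_V$ be the completed union of the rings of
all pointed connected finite \'etale coverings of $V$.
It is a perfectoid algebra with a continuous isometric action of $\pi_1(V)$.
We write $\ev$ for the evaluation at the base point, and
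for the induced maps of period rings.

\begin{lem}\label{inverse}
There is a continuous $\Q_p$-linear map
$\Psi\colon B'(\overline{R}_V)\to B(\overline{R}_V)$ such that
$x=\Psi(\varphi(x)-x)$ for all $x\in B(\overline{R}_V)$ with $\ev(x)=0$.
\end{lem}
\begin{proof}
The map $\varphi-1\colon B(\overline{R}_V)\to B'(\overline{R}_V)$ computes the
cohomology of the structure sheaf of the relative Fargues-Fontaine curve.
By \cite[Proposition II.2.5]{FS}, this is the pro-\'etale cohomology of
$\overline{R}_V$ with coefficients in $\Q_p$.
The spectrum of $\overline{R}_V$ is connected and has no non-trivial finite \'etale covering.
Hence $\varphi-1$ is surjective with kernel $\Q_p$.
We take a continuous linear form $\xi\colon B(\C)\to\Q_p$ with $\xi(1)=1$.
Then $(\varphi-1,\xi\circ\ev)$ is bijective,
and the claim follows from the open mapping theorem.
\end{proof}

\subsection{Decompletion on a circle}
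Let $T$ be the circle $|z|=1$ with base point $z=1$.
Let $z^{\flat}\in\overline{R}_T^{\flat}$ be the system of $p$-power roots of $z$ with
$\ev(z^{\flat})=1$. We put $\zz=[z^{\flat}]$.
We fix a compatible system $\epsilon\in\C^{\flat}$ of primitive $p$-power roots of unity,
and define $\kappa\colon\pi_1(T)\to\Z_p$ by
$\sigma(z^{\flat})=\epsilon^{\kappa(\sigma)}z^{\flat}$.
We take $\gamma$ with $\kappa(\gamma)=1$.
The ring of invariants of $\ker\kappa$ is
$R_{\infty}=\C\langle z^{\pm1/p^{\infty}}\rangle$.

Every element of $\Lambda_s(R_{\infty})$ is uniquely a convergent sum
$\sum_{\alpha\in\Z[1/p]}a_{\alpha}\zz^{\alpha}$ with $a_{\alpha}\in\Lambda_s(\C)$,
and its norm is $\max_{\alpha}|a_{\alpha}|_s$.
This follows by successive approximation, because
$|[x]-\sum[x_{\alpha}]\zz^{\alpha}|_s\leq s|x|$ for
$x=\sum x_{\alpha}(z^{\flat})^{\alpha}$.
We write $\Lambda_s(R_{\infty})=\Lambda_s^0\oplus\Lambda_s^1$,
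where $\Lambda_s^0$ and $\Lambda_s^1$ are the parts with
$\alpha\in\Z$ and $\alpha\notin\Z$ respectively.
For $\alpha\notin\Z$, we have $|\epsilon^{\alpha}-1|\geq p^{-1}>s$.
Hence $[\epsilon^{\alpha}]-1$ has an inverse of norm at most $p$, and
\begin{equation}\label{gamma}
 \gamma-1\ \textrm{has an inverse of norm at most $p$ on }\Lambda_s^1 .
\end{equation}
The same things hold for $s^p$ in place of $s$.

\begin{prop}\label{decomp}
Let $\rho\colon\pi_1(T)\to\Gamma(2)$ be a continuous homomorphism.
There is $P\in\GL_h(\Lambda_s(\overline{R}_T))$ with $\ev(P)=1$ and $|P-1|_s<1$
such that the matrices
\[
 \Theta_{\sigma}=P^{-1}\rho(\sigma)\sigma(P),\qquad \Phi=P^{-1}\varphi(P)
\]
have the following properties:
$\Theta_{\sigma}$ depends only on $\kappa(\sigma)$,
$\Theta_{\gamma}\in M_h(\Lambda_s^0)$, $|\Theta_{\gamma}-1|_s\leq p^{-3}$ and
$\Phi\in M_h(\Lambda_{s^p}^0)$.
\end{prop}
\begin{proof}
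We put $\Pi_n=\ker\kappa\cap\rho^{-1}(\Gamma(n))$ for $n\geq2$.
The invariants of $\Pi_{n+1}$ in $\overline{R}_T^{\flat}$ form a finite \'etale
Galois extension of the invariants of $\Pi_n$.
Hence they contain an element $b_n$ of trace $1$.
Replacing $b_n$ by a $p$-power root, we may assume $\prod_n|b_n|\leq2$.
The trace of $[b_n]$ differs from $1$ by an element of norm at most $s|b_n|<1$.
Dividing $[b_n]$ by this trace, we obtain an element $\beta_n$ of trace $1$
with $|\beta_n|_s\leq|b_n|$. We put
\[
 P_n=\sum_{\sigma\in\Pi_2/\Pi_n}\rho(\sigma)\,\sigma(\beta_2\cdots\beta_{n-1}),
\]
using any representatives.
Then $|P_{n+1}-P_n|_s\leq2s^n$.
The limit $P$ satisfies $|P-1|_s\leq2s^2\leq p^{-3}$ and
$\rho(\sigma)\sigma(P)=P$ for $\sigma\in\ker\kappa$.
Hence $\Theta_{\sigma}$ depends only on $\kappa(\sigma)$, and
$\Theta_{\sigma}$ and $\Phi$ are invariant under $\ker\kappa$.

We write $\Theta_{\gamma}=1+\Theta^0+\Theta^1$ with $\Theta^i\in M_h(\Lambda_s^i)$.
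By \eqref{gamma}, there is $N\in M_h(\Lambda_s^1)$ with $(1-\gamma)N=\Theta^1$ and
$|N|_s\leq p|\Theta^1|_s\leq p^{-2}$.
If we replace $P$ by $P(1+N)$, the new $\Theta_{\gamma}$ differs from
$1+\Theta^0$ by a matrix of norm at most $p^{-1}|\Theta^1|_s$.
Repeating this and passing to the limit, we may assume $\Theta^1=0$.

We have $\gamma(\Phi)=\Theta_{\gamma}^{-1}\Phi\,\varphi(\Theta_{\gamma})$.
The component $\Phi^1\in M_h(\Lambda_{s^p}^1)$ of $\Phi$ satisfies the same equation.
Hence $|(\gamma-1)\Phi^1|_{s^p}\leq p^{-3}|\Phi^1|_{s^p}$, and
$\Phi^1=0$ by \eqref{gamma}.
Finally, we replace $P$ by $P\ev(P)^{-1}$.
\end{proof}

\subsection{Analyticity of dilations}
For $j\geq2$, let $T_j\subset T$ be the disc $|z-1|\leq p^{-j}$.
For a positive integer $\lambda$, the map $[\lambda]\colon z\mapsto z^{\lambda}$
is the dilation by $\lambda$ in the coordinate $\log z$, and
gives an isomorphism $T_j\to T_{j+v(\lambda)}$.
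For $\sigma\in\pi_1(T_j)$, we write $[\lambda]\sigma$ for its image in $\pi_1(T)$.

\begin{thm}\label{analytic}
There is an integer $a_0\geq2$ with the following property.
For every continuous homomorphism $\rho\colon\pi_1(T)\to\Gamma(2)$ and
every $\sigma\in\pi_1(T_{a_0})$, there are $\ell_m(\sigma)\in p^mM$ such that
\[
 \log\rho([\lambda]\sigma)=\sum_{m\geq1}\ell_m(\sigma)\lambda^m
\]
for all positive integers $\lambda$.
\end{thm}
\begin{proof}
We put $R=\overline{R}_{T_2}$, and take $\sigma\in\pi_1(T_2)$.
The pointed map $[\lambda]\colon T_2\to T$ induces
$\iota_{\lambda}\colon\overline{R}_T\to R$, which satisfies
\[
 \sigma\circ\iota_{\lambda}=\iota_{\lambda}\circ[\lambda]\sigma,\qquad
 \ev\circ\,\iota_{\lambda}=\ev,\qquad \iota_{\lambda}(\zz)=\zz^{\lambda}.
\]
Here we write $\zz$ also for $\iota_1(\zz)$.
We take $P$ as in Proposition \ref{decomp}, and put $P_{\lambda}=\iota_{\lambda}(P)$.
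We write $\Phi=\sum_{n\in\Z}\Phi_n\zz^n$.
Then $|\Phi_n|_{s^p}\leq1$ and $\sum_n\Phi_n=\ev(\Phi)=1$. We have
\begin{align}
 \varphi(P_{\lambda})&=P_{\lambda}\sum_n\Phi_n\zz^{n\lambda},\qquad
 \ev(P_{\lambda})=1,\label{frob}\\
 \rho([\lambda]\sigma)&=\ev(\Theta_{[\lambda]\sigma})\,
 \ev(\sigma(P_{\lambda}))^{-1}.\label{mono}
\end{align}
We put $\lambda=p^b\mu$, and show that both factors in \eqref{mono} are
power series in $\mu$ if $b$ is large.
We use the following remark with $\vartheta=p^{-1/(2p)}$.
If $x$ is an element of a Banach algebra over $\Q_p$ with $\|x-1\|\leq\vartheta$,
then $x^{p^b\mu}=\exp(\mu\log x^{p^b})$ is a restricted power series in $\mu$
for large $b$. It tends to $1$ in the Gauss norm as $b\to\infty$, uniformly in $x$.

Since $|z^{\flat}-1|\leq p^{-1}$ in $R^{\flat}$, we have $\|\zz-1\|\leq\vartheta$ in $B(R)$.
Hence
\[
 \sum_n\Phi_n\zz^{np^b\mu}=1+E(\mu),\qquad E\in\mu\,M_h(B'(R)\langle\mu\rangle),
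\]
and $\|E\|\to0$ as $b\to\infty$, uniformly in $\rho$.
We take $\Psi$ as in Lemma \ref{inverse} for $V=T_2$,
and take $b$ such that $\|\Psi\|\,\|E\|<1$.
By \eqref{frob}, the matrix $P_{p^b\mu}$ is a fixed point of the contraction
\[
 Y\mapsto1+\Psi(YE(\mu))
\]
of $M_h(B(R))$.
The same formula defines a contraction of $M_h(B(R)\langle\mu\rangle)$,
where $\Psi$ is applied to the coefficients.
Its fixed point $Y(\mu)$ satisfies $\|Y-1\|<1$ and $Y(0)=1$.
Since $\Psi$ is $\Q_p$-linear, the uniqueness of fixed points gives
$P_{p^b\mu}=Y(\mu)$ for all positive integers $\mu$.
Hence the second factor in \eqref{mono} is given by an element of
$M_h(B(\C)\langle\mu\rangle)$ with norm at most $1$ and constant term $1$.

The operator $\tau\colon Y\mapsto\Theta_{\gamma}\gamma(Y)$ on
$M_h(B(\C)\langle\zz^{\pm1}\rangle)$ satisfies $\|\tau-1\|\leq\vartheta$ and
$\tau^n(1)=\Theta_{\gamma^n}$.
We have $\kappa([\lambda]\sigma)=\lambda\kappa(\sigma)$.
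By continuity, the first factor in \eqref{mono} is
$\ev(\tau^{p^b\mu\kappa(\sigma)}(1))$.
By the remark, it is a power series of the same kind.

Therefore $\rho([p^b\mu]\sigma)=1+\sum_{m\geq1}\rho_m\mu^m$ with
$\rho_m\in M_h(B(\C))$ and $\|\rho_m\|\leq1$,
where $b$ is independent of $\rho$ and $\sigma$.
Every continuous linear form on $B(\C)$ which kills $\Q_p$ kills the entries of all these values,
and hence those of all $\rho_m$.
Thus $\rho_m\in M$.
Substituting $p^2\mu$ for $\mu$ and taking the logarithm,
we obtain a series whose $m$-th coefficient is in $p^mM$.
Since $[p^{b+2}]\colon T_2\to T_{b+4}$ is an isomorphism, we can take $a_0=b+4$.
\end{proof}

\subsection{Indices between concentric discs}
We put $a=a_0+1$.

\begin{cor}\label{doubling}
Let $\LL$ be a small local system on the open unit disc.
Let $D_j$ be the closed disc of radius $p^{-j}$ around a fixed classical point.
Then the index $[G(D_j):G(D_{j+1})]$ is finite for $j\geq a$, and is
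bounded by a number depending only on $p$, $h$ and $c(G(D_a))$.
\end{cor}
\begin{proof}
Let $w$ be a coordinate vanishing at the center.
We embed $T$ in the disc by $z=1+w/p$, so that $T_j=D_{j+1}$.
We put $\mathfrak{h}=\Lie G(D_a)$, $f=c(G(D_a))+2$ and $L_j=L(G(D_{a+j}))$.
By Theorem \ref{analytic}, $L_j$ is spanned by the elements
\[
 \sum_{m\geq1}\ell_m(\sigma)p^{jm}\mu^m\qquad
 (\sigma\in\pi_1(D_a),\ \mu\in\Z_{>0}).
\]
In particular, all $\ell_m(\sigma)$ are in $\mathfrak{h}$.

Let $\xi$ be a linear form on $\mathfrak{h}$ with $\xi(\mathfrak{h}\cap M)=\Z_p$. We put
\[
 \nu_j=\min_{m,\sigma}\bigl\{v(\xi(\ell_m(\sigma)))+jm\bigr\}.
\]
Then $\xi(L_j)\subset p^{\nu_j}\Z_p$.
By Lemma \ref{group}.1, we have $\nu_0\leq f$.
Since $v(\xi(\ell_m(\sigma)))\geq m$, the minimum $\nu_0$ is attained at some $m\leq f$.
Comparing with this term, we see that for every $j$
the minimum $\nu_j$ is attained only for $m\leq f$.
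Hence $\nu_{j+1}\leq\nu_j+f$.

We take $\sigma$ which attains $\nu_j$.
By the Weierstrass preparation theorem, the series
$\sum_m\xi(\ell_m(\sigma))p^{jm}\mu^m$ is the product of $p^{\nu_j}$,
a unit of $\Z_p\langle\mu\rangle$ and a monic polynomial of degree $f'\leq f$.
The $f'$-th difference of this polynomial is $f'!$.
Hence $f!\,p^{\nu_j}\in\xi(L_j)$.
It follows that $f!\,p^f\xi(L_j)\subset\xi(L_{j+1})$.
Since $\xi$ is arbitrary, we obtain $f!\,p^fL_j\subset L_{j+1}$.
The claim follows from Lemma \ref{group}.3.
\end{proof}

\section{Genus of the components}\label{genus}
In this section, $\LL$ is an arbitrary $\Z_p$-local system.

\subsection{Dimension of the inertia groups}
We first assume that $X$ is compact and $\LL$ is small.
We fix a triangulation, and put $r_0=p^{-a-1}$.
For any point $y\in X$, we take $\bar{y}\in X(\C')$ above $y$.
The connected component containing $\bar{y}$ of the complement of the
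skeleton in $X_{\C'}$ is an open disc.
We normalize its radius to be $1$.
Let $H_y$ be the monodromy group of its open subdisc with center $\bar{y}$ and radius $r_0$.
If $y$ is of type $2$, let $r(y)$ be the radius of $U_y$ in this normalization.
Thus $r(y)=1$ on the skeleton, and any other point of type $2$ is the Shilov point of a
closed disc of radius $r(y)$ over $\C$.

\begin{prop}\label{semicont}
1. We have $\dim H_y=d(y)$ for $y$ of type $2$.\\
2. The function $y\mapsto\dim H_y$ is lower semi-continuous on $X$.\\
3. If $d$ is constant, then $c(H_y)$ is bounded on $X$.
\end{prop}
\begin{proof}
If $r(y)\geq r_0$, the first claim is Proposition \ref{sen}.
Otherwise, we take a classical point of the closed disc with Shilov point $y$,
and the discs $D_j$ around it.
By Lemma \ref{purity}, we have $G(D_j)\subset I_y\subset H_y\subset G(D_a)$ for large $j$.
Hence the first claim follows from Corollary \ref{doubling}.

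Let $\mathcal{F}$ be the direct image of $\mathcal{O}_{X_n}$ with its natural connection.
The dimension of the space of its horizontal sections on a disc is the number of
connected components of $X_n$ above the disc.
For the disc defining $H_y$, this is the number of the radii of convergence of
$\mathcal{F}$ at $y$ which are at least $r_0$.
These radii are continuous functions on $X$ by the main theorem of \cite{PP}.
Hence the number of components is upper semi-continuous in $y$,
and $|H_y\bmod p^n|$ is lower semi-continuous.
The second claim now follows from Lemma \ref{group}.2.

If $d$ is constant, then $\dim H_y$ is constant on $X$,
because the group at a classical point is also the group at nearby points of type $2$.
Then $c(H_y)$ is locally bounded by Lemma \ref{group}.2.
Since $X$ is compact, it is bounded.
\end{proof}

\begin{cor}\label{almostall}
Let $\LL$ be any local system on a curve, and let $y$ be of type $2$.
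Then $d$ has the constant value $d(y)$ on all but finitely many residue discs at $y$.
\end{cor}
\begin{proof}
Passing to $X_2$ and removing finitely many residue classes,
we may assume that $\LL$ is small on an affinoid with smooth reduction and Shilov point $y$.
Then $d\leq d(y)$ everywhere by Lemma \ref{purity}.
By Proposition \ref{semicont}, we have $d\geq d(y)$ on a neighborhood of $y$.
Such a neighborhood contains all but finitely many residue discs.
\end{proof}

\subsection{Boundedness}
\begin{thm}\label{criterion}
Let $\LL$ be a $\Z_p$-local system on a compact curve $X$.
Assume that $\dim I_y$ is the same for all points $y$ of type $2$.
Then the set $S$ of the points where $G_y/I_y$ is infinite is finite,
and $g_{\infty}$ is bounded outside $S$.
\end{thm}
\begin{proof}
Passing to $X_2$, we may assume that $\LL$ is small.
We fix a triangulation.
Let $e$ be the value of $d$, and let $c$ be an integer bounding $c(H_y)$ on $X$.
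If $G_y/I_y$ is finite, then $g_{\infty}(y)$ is finite by Lemma \ref{insep}.
Hence it suffices to show that $G_y/I_y$ is finite and $g_{\infty}(y)$ is
bounded when $y$ is not a vertex.

First, we assume $r(y)\geq r_0$. We have $\dim G_y=e$.
If $y$ is on the skeleton, this follows from Lemma \ref{annulus}.
Otherwise, it follows from Lemma \ref{purity} applied to a slightly larger closed disc.
Thus the groups $H_y\subset I_y\subset G_y$ have the same dimension, and
$G_y\subset\widehat{H}_y$.
By Lemma \ref{group}.1, we obtain $G_y\cap\Gamma(c+2)\subset I_y$.
By Lemma \ref{insep}, $g_{\infty}(y)$ is the genus of a point of $X_{c+2}$.
This compact curve has only finitely many points of positive genus.

Next, we assume $r(y)<r_0$.
We take a classical point $x$ of the closed disc with Shilov point $y$,
and the discs $D_j$ around $x$.
There is $j\geq a$ such that $p^{-j-2}<r(y)\leq p^{-j-1}$.
By Lemma \ref{purity}, we have
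\[
 G(D_{j+2})\subset I_y\subset G_y\subset G(D_j).
\]
The group $G(D_a)$ contains $H_x$ as an open subgroup by Corollary \ref{doubling}.
Hence $c(G(D_a))\leq c$.
Again by Corollary \ref{doubling}, the index $[G(D_j):G(D_{j+2})]$ is bounded
independently of $x$ and $j$.
Let $N$ be the largest normal subgroup of $G(D_j)$ contained in $G(D_{j+2})$.
Its index $n$ is also bounded.
By Lemma \ref{insep} and Lemma \ref{bdeg}, we obtain $2g_{\infty}(y)\leq n\log_pn$.
\end{proof}

\section{Monodromy of $p$-divisible groups}\label{pdiv}
In this section, we determine the Lie algebras of the monodromy groups of discs
for a family of $p$-divisible groups.
We fix an embedding $W(k)\to\mathcal{O}_{\C}$ inducing the identity on $k$.

\subsection{Additive characters}
Let $X$ be a connected curve.
By \cite[Proposition 3.23 and Lemma 3.24]{Sc}, the first direct image of
$\widehat{\mathcal{O}}$ from the pro-\'etale site is $\Omega^1$,
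where the Tate twist is trivialized by $\epsilon$, and
the Kummer class of a unit $u$ corresponds to $du/u$.
Hence a continuous homomorphism $\psi\colon\pi_1(X)\to\Q_p$ defines a
differential form $\omega(\psi)$ on $X$.
We extend $\omega$ linearly to homomorphisms with values in finite extensions of $\Q_p$ in $\C$.

\begin{lem}\label{additive}
Let $x\in X(\C)$. A continuous homomorphism $\psi\colon\pi_1(X)\to\Q_p$
is trivial on some disc around $x$ if and only if $\omega(\psi)=0$.
\end{lem}
\begin{proof}
If $\psi$ is trivial on a disc, then $\omega(\psi)$ vanishes there, and hence on $X$.
For the converse, we may assume that $\psi$ takes values in $\Z_p$ and
$X$ is a closed disc.
Then $\psi\bmod p^n$ is the Kummer class of a unit $u_n$ with $u_n(x)=1$, and
$\omega(\psi)=\lim_ndu_n/u_n$.
If this is zero, then $\log u_m\to0$ uniformly on a fixed smaller disc.
On that disc, $u_m$ is a $p^n$-th power if $m$ is large compared with $n$.
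Hence $\psi$ is trivial there.
\end{proof}

\subsection{Curves in Rapoport-Zink spaces}
Let $\mathcal{M}$ be the generic fiber over $\C$ of the
Rapoport-Zink space of a $p$-divisible group over $k$.
Let $\mathbb{V}$ be the rational Tate module of the universal $p$-divisible group.
We recall the following from \cite[Chapter 5]{RZ} and \cite[Lectures 23 and 24]{SW}.
There is a vector bundle $\mathcal{E}$ on the Fargues-Fontaine curve of $\C$,
with fiber $N$ at the point $\infty$, and an analytic period morphism from
$\mathcal{M}$ to a Grassmannian of $N$.
For a perfectoid space over $\mathcal{M}$, the bundle $\mathbb{V}\otimes\mathcal{O}$
on its relative Fargues-Fontaine curve is functorially identified with the
subsheaf of $\mathcal{E}$ formed by the sections whose value at $\infty$ lies in the
subspace given by the period morphism.
The global sections of $\mathbb{V}\otimes\mathcal{O}$ are the sections of $\mathbb{V}$.

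\begin{prop}\label{open}
Let $X$ be a connected curve with a morphism to $\mathcal{M}$,
and let $\LL$ be the pull-back of the Tate module.
Let $\mathbf{H}$ be the Zariski closure of $G(X)$ in $\GL_h$ over $\Q_p$.
Then $\mathbf{H}$ is connected, its abelianization is a vector group,
and $G(D)$ is open in $\mathbf{H}(\Q_p)$ for every disc $D\subset X$.
\end{prop}
\begin{proof}
Shrinking $D$, we may assume that $D$ is closed, $G(D)\subset\Gamma(2)$, and
the monodromy groups of all subdiscs are open in $G(D)$.
Every element of $\Gamma(2)$ lies in the Zariski closure of the group generated by
any of its $p$-power powers.
Hence all subdiscs give the same Zariski closure $\mathbf{H}_D$, and it is connected.
In the sequel, $\mathbb{W}$ denotes a finite direct sum of local systems
$\mathbb{V}^{\otimes i}\otimes(\mathbb{V}^{\vee})^{\otimes j}$,
and $\mathcal{E}_{\mathbb{W}}$ and $N_{\mathbb{W}}$ denote the same constructions applied to
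$\mathcal{E}$ and $N$.
Let $t$ be a uniformizer of $B_{\mathrm{dR}}^+(\C)$.

\medskip
\noindent\textbf{1. Invariant vectors}\ \
We show that a section $w$ of $\mathbb{W}$ on a subdisc of $D$ is invariant under $G(X)$.
We take a circle $T$ in this subdisc.
Over $R_{\infty}$, the section $w$ gives a section of $\mathcal{E}_{\mathbb{W}}$ with a
pole of finite order at $\infty$.
The coordinates of its expansion at $\infty$ are $\gamma$-invariant series
$\sum_{\alpha}a_{\alpha}\zz^{\alpha}$ with $a_{\alpha}\in B_{\mathrm{dR}}(\C)$.
Since $[\epsilon^{\alpha}]\neq1$ for $\alpha\neq0$, these series are constant.
Let $w_0$ be the meromorphic section of $\mathcal{E}_{\mathbb{W}}$ given by
the fiber of $w$ at the base point.
Then the expansion of $w_0$ lies in the lattice
$\Xi_x=\mathbb{W}_x\otimes B_{\mathrm{dR}}^+$ for every $x\in T(\C)$.

We choose a coefficient field $\C\subset B_{\mathrm{dR}}^+(\C)$, which need not be continuous,
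and identify the completion of $\mathcal{E}$ at $\infty$ with $N[[t]]$.
For any $\C'$, we can extend it to a coefficient field of $B_{\mathrm{dR}}^+(\C')$.
For $x\in X(\C')$, we have
$\mathbb{V}_x\otimes B_{\mathrm{dR}}^+=\mu_x(t)N_{\C'}[[t]]$,
where $\mu_x$ is a cocharacter with weight $0$ on the subspace given by $x$ and
weight $1$ on a complement.
We write $w_0=\sum_jw_jt^j$ with $w_j\in N_{\mathbb{W}}$.
Then $w_0\in\Xi_x$ if and only if each $w_j$ lies in the sum of the weight spaces of
$\mu_x$ of weights at most $j$.
These sums form algebraic subbundles on the Grassmannian.
Hence the condition defines a Zariski closed subset of $X$.
It contains $T(\C)$, and so it is $X$.

Thus, over any perfectoid space over $X$, the meromorphic section $w_0$ of
$\mathbb{W}\otimes\mathcal{O}$ has no pole at any geometric point.
Since perfectoid rings are uniform, it has no pole.
Hence it is a section of $\mathbb{W}$ on $X$, and it agrees with $w$ at the base point.

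\medskip
\noindent\textbf{2. Invariant lines}\ \
We show that $\mathbf{H}_D$ acts trivially on every stable line in a fiber of
$\mathbb{W}\otimes\overline{\Q}_p$.
Let $\chi$ be the character of $G(D)$ on such a line.
Over $\overline{R}_D$, we expand a generator of the line at $\infty$ in a basis of
$\mathcal{E}_{\mathbb{W}}$, using $\overline{\Q}_p\subset B_{\mathrm{dR}}^+(\C)$.
The leading coefficient of a non-zero coordinate is a non-zero element
$f\in\overline{R}_D$ on which $\pi_1(D)$ acts by $\chi^{\pm1}$.
We approximate $f$ by a function on a finite covering.
Near a classical point where this function attains its norm, we find a subdisc
over which a pull-back of $f$ is a constant times an element $f_1$ with $|f_1-1|\leq p^{-2}$.
On this subdisc, $\log\chi$ is the coboundary of $\pm\log f_1$.
Hence $\omega(\log\chi)=0$ on $D$.

The same holds for the Galois conjugates of $\chi$,
and hence for the coordinates of $\log\chi$ in a basis over $\Q_p$.
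By Lemma \ref{additive}, $\chi$ is trivial on a subdisc.
Therefore $\mathbf{H}_D$ acts trivially on the line.

\medskip
\noindent\textbf{3. The monodromy group}\ \
By Chevalley's theorem, $\mathbf{H}_D$ is the stabilizer of a line in a fiber of some $\mathbb{W}$.
By the two steps above, $G(X)$ fixes this line. Hence $\mathbf{H}=\mathbf{H}_D$.
Every character of $\mathbf{H}$ over $\overline{\Q}_p$ is a subquotient of some
$\mathbb{W}\otimes\overline{\Q}_p$.
Hence it is the ratio of the characters of two stable lines in exterior powers,
and so it is trivial.
Thus the abelianization of $\mathbf{H}$ is a vector group.
The image of $G(D)$ in it is closed and Zariski dense, and hence open.
On the other hand, $\Lie G(D)$ and its algebraic hull $\Lie\mathbf{H}$ have the same
derived algebra (\cite[7.9]{Bo}).
Therefore $\Lie G(D)=\Lie\mathbf{H}$.
\end{proof}

\begin{cor}\label{RZ}
Let $X$ be a compact curve with a morphism to $\mathcal{M}$.
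Then the genus of the points of the coverings $X_n$ is bounded independently of $n$.
\end{cor}
\begin{proof}
We may assume that $X$ is connected.
By Proposition \ref{open} over $\C'$, every group $I_y=G(U_y)$ is open in $G(X)$.
Hence Theorem \ref{criterion} applies with $S=\emptyset$.
\end{proof}

\begin{cor}\label{kummer}
Let $X$ be a connected curve with a morphism to $\mathcal{M}$.
Let $\mathbb{K}$ be a $\Z_p$-local system on $X$ which is an extension of two constant ones.
If $\LL[1/p]$ is a subquotient of $\mathbb{V}\oplus\mathbb{K}[1/p]$, then
the function $d$ of $\LL$ is constant.
\end{cor}
\begin{proof}
The monodromy representation $\rho$ of $\mathbb{V}\oplus\mathbb{K}[1/p]$ takes values in
$\mathbf{G}=\mathbf{H}\times\mathbb{G}_a^m$ for some $m$.
For $x\in X(\C')$, let $\mathfrak{n}_x\subset\Lie\mathbf{G}$ be the Lie algebra of the
monodromy group of a sufficiently small disc around $x$.
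It surjects onto $\Lie\mathbf{H}$ by Proposition \ref{open}.
Hence it contains the derived algebra of $\Lie\mathbf{G}$.
Since the abelianization of $\mathbf{G}$ is a vector group,
$\mathfrak{n}_x$ is cut out by the homomorphisms $\psi\colon\mathbf{G}\to\mathbb{G}_a$
such that $\psi\circ\rho$ is trivial on a disc around $x$.
By Lemma \ref{additive}, this condition means $\omega(\psi\circ\rho)=0$.
Hence $\mathfrak{n}_x$ is independent of $x$ and $\C'$.
By Proposition \ref{sen}, $d(y)$ is the dimension of the image of
$\mathfrak{n}_{\bar{y}}$ in the endomorphisms of the subquotient.
\end{proof}

\section{Families of abelian varieties}\label{abel}
\subsection{The main theorem}
\begin{thm}\label{main}
Let $X$ be a smooth algebraic curve over $\C$ with smooth compactification $X^{\mathrm{c}}$.
Let $\LL$ be the $p$-adic Tate module of an abelian scheme $\mathcal{A}$ over $X$.
There are a finite set $S$ of points of type $2$, and finitely many branches
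$b_1,\ldots,b_m$ at points of $S\cup(X^{\mathrm{c}}\setminus X)$, with the following property.
For any open annuli $A_1,\ldots,A_m$ representing these branches,
the function $g_{\infty}$ is bounded outside $S\cup A_1\cup\cdots\cup A_m$.
\end{thm}
\begin{proof}
We first show that there is a triangulation $S$ of $X^{\mathrm{c}}$ such that
$d$ is constant on each connected component of $X\setminus S$.
For this, we may pass to a finite \'etale covering of $X$.
By Zarhin's trick, $\mathcal{A}$ is a direct factor of a principally polarized
abelian scheme $\mathcal{A}'$.
We may assume that $\mathcal{A}'$ has a full level structure of level at least $3$ and prime to $p$.
Then $X^{\mathrm{c}}$ maps to a smooth projective toroidal compactification of the
Siegel moduli space over $W(k)$.
This map extends to some semi-stable model of $X^{\mathrm{c}}$.
Let $S$ be the corresponding triangulation.

Let $Z$ be a connected component of $X\setminus S$.
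It is the tube of a closed point of the model with finitely many classical points removed.
Hence it maps to the generic fiber of $\Spf R$, where $R$ is the complete local ring
of the compactification at a closed point.
Let $U\subset\Spec R$ be the complement of the boundary.
By \cite[Chapters III and IV]{FC}, the Tate module of the universal abelian scheme on $U[1/p]$
is that of a $1$-motive $[Y\to\widetilde{G}]$.
Here $\widetilde{G}$ is an extension of an abelian scheme by a split torus $\mathcal{T}$ over $R$,
$Y$ is a lattice, and the composite of $\iota\colon Y\to\widetilde{G}(U)$ with the
projection to the abelian scheme is defined over $R$.
Since $R$ is local, we can write $\iota=\iota_0+\iota_1$ with
$\iota_0\colon Y\to\widetilde{G}(R)$ and $\iota_1\colon Y\to\mathcal{T}(U)$.

The $1$-motive given by $\iota_0$ has a $p$-divisible group over $R$.
This is a deformation of its special fiber, and hence defines a morphism from $Z$ to a
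space $\mathcal{M}$ as in Section \ref{pdiv}.
The Tate module $\mathbb{K}$ of the $1$-motive $[Y\to\mathcal{T}]$ given by $\iota_1$ is an
extension of constant local systems on $Z$.
By the construction of the Baer sum, the rational Tate module of $\mathcal{A}'$ on $Z$ is a
subquotient of $\mathbb{V}\oplus\mathbb{K}[1/p]$.
Hence $d$ is constant on $Z$ by Corollary \ref{kummer}.

Now let $b_1,\ldots,b_m$ be the branches at the points of $X^{\mathrm{c}}\setminus X$,
together with the branches at the points $y\in S$ along which the value of $d$ is not $d(y)$.
They are finite in number by Corollary \ref{almostall}.
We may shrink the annuli $A_i$ so that they are disjoint and do not meet $S$.
Their complement in $X$ is a compact analytic domain, and $d$ is constant on
each of its connected components.
Applying Theorem \ref{criterion} to these components, we obtain a bound for $g_{\infty}$
outside the points where $G_y/I_y$ is infinite.

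It remains to put these points in a finite set independent of the annuli.
We enlarge $S$ so that it contains the image of a triangulation of $X_2^{\mathrm{c}}$.
Let $y\notin S$ be of type $2$.
Then a point of $X_2$ above $y$ lies on the skeleton of an open annulus, after we remove at most
finitely many closed discs containing cusps.
There are only finitely many $y$ for which such a removal is necessary,
and we add them to $S$.
For the other $y$, we can take the annulus above $X\setminus S$, where $d$ is constant.
Then $G_y/I_y$ is finite by Lemma \ref{annulus}.
\end{proof}

\subsection{Components of unbounded genus}
In this subsection, we assume that $p$ is odd.
Let $E_{\lambda}$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$. We put $c=\sqrt{p}$.
We consider the family $E_{\lambda}\times E_{\lambda+c}$ over
$X=\mathbb{A}^1\setminus\{0,1,-c,1-c\}$.
We take $\lambda_0\in W(k)$ with supersingular reduction, and put $t=\lambda-\lambda_0$.

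\begin{thm}\label{example}
Let $n\geq1$ and $m=p^{n+1}+p^n-2$.
Let $y$ be the Shilov point of the disc $v(t)\geq(p-1)/(2m)$.
Then the residual curve of a point of $X_{n+1}$ above $y$ dominates the curve $z^p-z=w^m$.
Hence its genus is at least $(p-1)(m-1)/2$.
In particular, $g_{\infty}$ is unbounded on the complement of any finite set in the disc $v(t)>0$.
\end{thm}
\begin{proof}
We work in an algebraic closure of $\mathcal{H}(y)$, and
write $x\sim x'$ if $v(x-x')>v(x)$.
We put $e=1/(2m)$, so that $v(t)=(p-1)e$ and $v(c)=me$.
Let $F$ and $F'$ be the formal groups of $E_{\lambda}$ and $E_{\lambda+c}$.
Modulo $p$, the series $[p]_F\in W(k)[[t,x]]$ is a series in $x^p$.
It has height two at $t=0$, and the Hasse invariant has a simple zero there.
Hence there are $\alpha,\beta\in W(k)^{\times}$ such that
\begin{equation}\label{mult}
 [p]_F(x)=\alpha tx^pu_1+\beta x^{p^2}u_2+pxu_3,
\end{equation}
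where $u_i\in W(k)[[t,x]]$ and $u_1(0,0)=u_2(0,0)=1$.
The series $[p]_{F'}$ is obtained by replacing $t$ with $t+c\sim t$.

By the Newton polygon, $[p]_F$ has a root $x_1$ of valuation $e/p$.
We put $\tau=x_1^p$. Then $v(\tau)=e$ and $\alpha t\sim-\beta\tau^{p-1}$.
We choose $x_i$ for $i\geq2$ with $[p]_F(x_i)=x_{i-1}$.
We construct $x_i'=x_i+_{F'}\eta_i$ such that
$[p]_{F'}(x_1')=0$ and $[p]_{F'}(x_i')=x_{i-1}'$.
The first condition is $[p]_{F'}(\eta_1)=\eta_0$, where
$\eta_0$ is the inverse of $[p]_{F'}(x_1)$ in $F'$.
By \eqref{mult}, we have $\eta_0\sim-\alpha c\tau$.
Since $F\equiv F'\pmod{c}$, the condition for $i\geq2$ has the form
\[
 [p]_{F'}(\eta_i)=\eta_{i-1}',\qquad \eta_{i-1}'\equiv\eta_{i-1}\pmod{c}.
\]
If $pe<v(\eta)<1$, the Newton polygon shows that $[p]_{F'}(x)=\eta$ has a root with
$-\beta\tau^{p-1}x^p\sim\eta$.
Hence we can choose $\eta_1,\ldots,\eta_n$ successively so that
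\[
 -\beta\tau^{p-1}\eta_i^p\sim\eta_{i-1},\qquad
 v(\eta_i)=(p^{n+1-i}+p^{n-i}-1)e .
\]
Indeed, these valuations are less than $1$ for $i\geq0$, less than $v(c)$ for $i\geq1$,
and greater than $pe$ for $i<n$.
Eliminating $\eta_0,\ldots,\eta_{n-1}$, we obtain
\begin{equation}\label{elim}
 (\eta_n/\tau^p)^{p^n}\sim\beta'c\,\tau^{-m}
\end{equation}
with some $\beta'\in W(k)^{\times}$.

We have $v(\eta_n)=pe$. Hence every choice of $\eta_{n+1}$ has valuation $e/p$.
By \eqref{mult}, the unit $z_0=\eta_{n+1}^p/\tau$ satisfies
$\beta(z_0^p-z_0)\sim\eta_n/\tau^p$.
Let $z$ and $w$ be the reductions of $z_0^{p^n}$ and $c^{1/m}/\tau$.
Then $w$ is transcendental over $k$, because $\alpha t\sim-\beta\tau^{p-1}$.
After multiplying $w$ by a constant, \eqref{elim} gives $z^p-z=w^m$.

The elements $\tau$ and $\eta_{n+1}$ lie in the field generated over $\mathcal{H}(y)$ by
the $p^{n+1}$-torsion points of the two elliptic curves.
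Hence $z$ and $w$ lie in the residue field at a point of $X_{n+1}$ above $y$.
Since $m$ is prime to $p$, the field $k(z,w)$ has genus $(p-1)(m-1)/2$.
\end{proof}

\end{document}
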